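\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\NN}{\mathsf N}
\renewcommand{\SS}{\mathsf S}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\CL}{CL}

\title[Simultaneous conjugacy in the Grigorchuk group]{The Simultaneous Conjugacy Search Problem in the Grigorchuk Group is solvable in nearly optimal polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Simultaneous Conjugacy Problem in the Grigorchuk group $\Gamma$ is decidable in time $O(n^{3.3})$, that a conjugator can be written down in time $O(n^{4.2997\ldots})$, and that the last bound is optimal up to a power of $\log n$. For single elements a conjugator is found in time $O(n^{2.546})$, and no exponent below $2.172$ is possible. The proofs also give the exact growth of $\Gamma$ and the exponent of its period growth.
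\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first Grigorchuk group $\Gamma$, introduced in \cite{G80}, is an infinite torsion group of intermediate growth, and a standard test case for algorithms in groups without a finite presentation. We refer to \cite{Harpe,G05} for its basic theory. This paper concerns the Conjugacy Problem (CP) in $\Gamma$ in its simultaneous form: given words $u^{(1)},v^{(1)},\ldots,u^{(k)},v^{(k)}$ of total length $n$, decide whether some $x\in\Gamma$ satisfies $x^{-1}u^{(i)}x=v^{(i)}$ for all $i$. The number $k$ is part of the input. The {\em search} problem asks, in addition, for a word in the generators that represents such an $x$.

The earlier work deals with $k=1$. Leonov \cite{Leonov} and Rozhkov \cite{Rozhkov} showed that CP is decidable, and Grigorchuk and Wilson \cite{GW} extended this to a class of branch groups. Lysenok, Myasnikov and Ushakov \cite{LMU} gave a decision algorithm with time bound $O(n^8)$, and Miasnikov and Vassileva \cite{MV} gave one in logarithmic space. The best known result is due to Modi, Seedhom and Ushakov \cite{MSU}: CP is decidable in linear time, and a conjugator can be found in polynomial time. Two questions remain. Can the search be done in linear time too, and if not, what does it cost? And what happens for $k>1$? Kahrobaei, Malik and Savchuk \cite{KMS} single out the simultaneous search problem as the one most relevant to cryptography, and report that no results on it are known for automaton groups.

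Let $\alpha=1.23375\ldots$ be the real root of $2x^3-x^2-x-1$, and let $\rho=5.89389\ldots$ be the real root of $8x^3-45x^2-12x-4$. Put
$$\lambda=2\alpha,\qquad \kappa=\frac{\log 2}{\log\alpha}=3.2997\ldots,\qquad \nu=\frac{\log 8}{\log\rho}=1.1722\ldots.$$
We prove the following.
\begin{itemize}
\item Simultaneous CP is decidable in time $O(n^\kappa)$, and the search problem is solvable in time $O(n^{\kappa+1})$ (Theorem \ref{th:main}).
\item The exponent $\kappa+1$ is optimal. Already for $k=2$ the only conjugator may have length at least $n^{\kappa+1}/(\log n)^{C}$ (Theorem \ref{th:optimal}).
\item For $k=1$ the search takes time $O(n^{2.546})$, while the shortest conjugator may have length at least $n^{1+\nu-o(1)}$ (Theorems \ref{th:single} and \ref{th:single-lower}). So the linear time bound of \cite{MSU} does not extend to the search problem, and the conjugator length function of $\Gamma$ (see \cite{BRS} for this invariant) is superquadratic.
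\end{itemize}

Our algorithm is the branching process of \cite{G05,LMU}, run on sets of pairs. The new difficulty is that a branching step may double the number of pairs and increase their total length. We therefore measure a set of words by its {\em spread}, the least norm of a closed path that passes near all of them, and show that the spread contracts at the rate found by Bartholdi \cite{B98} for one word. The main technical result is a converse to this contraction (Theorem \ref{th:sections}): an element whose sections on level $L$ are bounded has length $O(\lambda^L)$. It combines a substitution of Bartholdi and Erschler \cite{BE} with a classical double commutator identity, and it serves both to write short conjugators and to build hard inputs.

The same tools settle two growth questions. The ball of radius $n$ in $\Gamma$ has $\exp\Theta(n^{\log2/\log\lambda})$ elements (Corollary \ref{co:growth}). The upper bound here is from \cite{B98}; Erschler and Zheng \cite{EZ} proved the lower bound with a loss of $\epsilon$ in the exponent, and the removal of this loss is posed as an open problem in \cite{G26}. Further, the largest order of an element in this ball is $n^{\nu+o(1)}$ (Theorem \ref{th:single-lower}), which improves the bound $O(n^{3/2})$ of Bartholdi and \v{S}uni\'c \cite{BS}.

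We do not determine the exact exponent of the search problem for $k=1$; we expect it to be $1+\nu$. Nor do we know whether the decision problem for tuples can be solved in linear time. Our lower bounds concern conjugators written as words, and do not apply to compressed output.

\section{Preliminaries on the Grigorchuk group}

This section fixes notation. The standard facts quoted in it can be found in \cite[Chapter VIII]{Harpe} and \cite[Section 2]{LMU}. Running times refer to a random access machine.

\subsection{The group $\Gamma$}

Automorphisms of the binary tree $\{0,1\}^*$ act on the right. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. The {\em section} $g_w$ of $g$ at a vertex $w$ is defined by $(ww')g=(wg)(w'g_w)$, so that $(gh)_w=g_wh_{wg}$. If $a$ is the automorphism that changes the first digit, then $g=(g_0,g_1)a^{\eps(g)}$ with $\eps(g)\in\mathbb Z_2$, and we call $g$ {\em even} or {\em odd} accordingly. Indices $0,1$ are added modulo $2$. An automorphism is {\em supported at} $w$ if it fixes all vertices that do not begin with $w$.

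The group $\Gamma$ is generated by $a$ and
$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b).$$
It is an infinite $2$-group, transitive on each level, with $(ad)^4=1$ and $\Gamma/\Gamma'\simeq\mathbb Z_2^3$. Its Word Problem is decidable in time $O(n\log n)$. We denote by $\bar g$ the image of $g$ in $\Gamma/\Gamma'$, by $|g|$ the length of $g$, and by $St(L)$ the pointwise stabilizer of level $L$ in $\Gamma$.

The set $V=\{1,b,c,d\}$ is a Klein four-group, and $\Gamma$ is a quotient of $\Gamma_0=\gp a*V$. We identify elements of $\Gamma_0$ with {\em reduced} words, in which $a$ alternates with letters from $\{b,c,d\}$. The formulas above define a homomorphism $\Gamma_0\to\Gamma_0\wr\mathbb Z_2$. Hence reduced words have sections too. They are computed in linear time and satisfy
\begin{equation}\label{eq:half}
|g_i|\le(|g|+1)/2 .
\end{equation}

\subsection{The subgroups $K$, $B$ and $M$}

Let $K$ and $B$ be the normal closures in $\Gamma$ of $(ab)^2$ and of $b$. Then $K$ has index $16$, and $K\times K\le K\le St(1)$, where $K\times K=\{(h,h')\mid h,h'\in K\}$. The quotient of $\Gamma_0$ by the relations $(ab)^2=(ad)^4=1$ has order at most $16$, so it is $\Gamma/K$. Thus $B=K\cup bK$, and $\Gamma/B\simeq\gp{a,d}$ is dihedral of order $8$. Since $d=(1,b)$ and $ada=(b,1)$, we have $B\times B\le\Gamma$. The inclusion $K\times K\le K$ has two immediate consequences.

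\begin{lemma}\label{le:K}
The following hold:
\begin{itemize}
\item[1)] For $x_0,x_1\in\Gamma$, whether $(x_0,x_1)a^e$ lies in $\Gamma$, and if so in which coset of $K$, depends only on $e$, $Kx_0$ and $Kx_1$.
\item[2)] A subgroup of finite index in $\Gamma$ contains nontrivial elements supported at any given vertex. Hence its centralizer is trivial.
\end{itemize}
\end{lemma}

Put $M=[K,K]$. As $K$ is a finitely generated torsion group, $M$ is a normal subgroup of finite index in $\Gamma$, and $M\times M\le M$. Fix a finite symmetric generating set $\CC$ of $M$ that consists of nontrivial commutators $[h,h']$ with $h,h'\in K$. By Reidemeister--Schreier rewriting, a word of length $m$ that represents an element of $M$ is converted in time $O(m)$ into a product of $O(m)$ elements of $\CC$.

\subsection{Two substitutions}

A {\em syllable word} is a positive word in $ab,ac,ad$. These three elements generate $\Gamma$, since $d=(ab)^{-1}ac$. As $\Gamma$ is torsion, syllable words represent all of its elements. We use the substitution $\zeta$ of \cite{BE} and the substitution $\sigma$ of \cite{Lys}:
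$$
\begin{array}{llll}
\zeta: & ab\mapsto ab\,ad\,ac, & ac\mapsto ab\,ab, & ad\mapsto ac\,ac;\\
\sigma: & ab\mapsto ac\,ad, & ac\mapsto ac\,ab, & ad\mapsto ac\,ac.
\end{array}
$$
The next lemma is essentially known, see \cite{BE,EZ,Harpe}.

\begin{lemma}\label{le:subst}
If a syllable word $z$ represents $h\in K$, then $\zeta(z)$ represents $(h^a,h)$ and $\sigma(z)$ represents $(1,h)$.
\end{lemma}

\begin{proof}
The involution $\tau=(a,a)a$ commutes with every $(g^a,g)$. We have $\zeta(ab)=(ba,ab)\tau$, $\zeta(ac)=(ca,ac)$ and $\zeta(ad)=(da,ad)$. So $\zeta(z)=(z^a,z)\chi(z)$, where $\chi$ is the homomorphism on $\Gamma_0$ with $b\mapsto1$ and $a,c,d\mapsto\tau$. Similarly $\sigma(z)=(\chi'(z),z)$, where $\chi':\Gamma_0\to\Gamma$ is given by $a\mapsto d$, $b\mapsto1$ and $c,d\mapsto a$. Both $\chi$ and $\chi'$ kill $(ab)^2$ and $(ad)^4$, so they factor through $\Gamma/K$.
\end{proof}

From now on we also regard $\zeta$ and $\sigma$ as endomorphisms of $K$.

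\section{Splittings}

In this section we estimate how fast words, and finite sets of words, shrink when they are replaced by their sections.

\subsection{Weights}

Weighted lengths were introduced in this setting in \cite{B98}. We need to vary them from level to level. A {\em weight} is a triple $\gamma=(\gamma_b,\gamma_c,\gamma_d)$ of positive numbers that satisfies the triangle inequalities. For a reduced word or a syllable word $g$, let $\|g\|_\gamma$ be the sum of $\gamma_y$ over all occurrences of letters $y\in\{b,c,d\}$ in $g$. With $\mu=\min\{\gamma_b,\gamma_c\}$ put
$$\NN\gamma=\Big(\frac{\gamma_b+\gamma_c+\gamma_d}2,\ \gamma_b,\ \gamma_c\Big),\qquad
\SS\gamma=(\gamma_d+\mu,\ \gamma_b+\mu,\ \gamma_c+\mu).$$
These triples are again weights.

\begin{lemma}\label{le:weights}
For every weight $\gamma$ there is a constant $C$ such that, for all reduced words $g$ and syllable words $z$:
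\begin{itemize}
\item[1)] each of $\|g_0\|_{\NN\gamma}+\|g_1\|_{\NN\gamma}$, $\|g_0g_1\|_{\NN\gamma}$, $\|g_1g_0\|_{\NN\gamma}$ is at most $\|g\|_\gamma+C$;
\item[2)] $\|g_i\|_{\SS\gamma}\le\|g\|_\gamma+C$ for $i=0,1$;
\item[3)] $\|\zeta(z)\|_\gamma=2\|z\|_{\NN\gamma}$, and $\|\sigma(z)\|_\gamma=\|z\|_{\SS\gamma}$ if $\gamma_c\le\gamma_b$.
\end{itemize}
\end{lemma}

\begin{proof}
For 1) put $A=(\gamma_b+\gamma_c-\gamma_d)/2$ and give the letters $a,b,c,d$ the costs $A$, $\gamma_d$, $\gamma_b-A$, $\gamma_c-A$. The costs are nonnegative and the last three satisfy the triangle inequalities, so reduction does not increase the cost of a word. A letter $y\ne a$ of $g$ contributes letters of total cost $\gamma_y$ to the two sections. Finally, the cost of a reduced word differs from its $\NN\gamma$-norm by at most $A$.

For 2) argue in the same way with the costs $\mu,\gamma_d,\gamma_b,\gamma_c$. Now a letter $y\neq a$ of $g$ contributes to $g_i$ at most one letter, of cost at most $\gamma_y$. Item 3) is checked on the three syllables.
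\end{proof}

The weight $\gamma^\circ=(\alpha^2,\alpha,1)$ satisfies $\NN\gamma^\circ=\alpha\gamma^\circ$. So $\zeta$ multiplies the $\gamma^\circ$-norm by $\lambda$, and iteration of 1) gives
\begin{equation}\label{eq:contract}
\sum_{|w|=L}|g_w|\le C(\alpha^{-L}|g|+2^L)\qquad(g\in\Gamma,\ L\ge0).
\end{equation}

\subsection{Finite sets of words}

For an arbitrary word $z$ let $\|z\|$ be its cost, as in the proof of item 1) with $\gamma=\gamma^\circ$. Up to scaling this is the norm used in \cite{LMU}. All four letters have costs in $(0,1]$, and
\begin{equation}\label{eq:letters}
\|a\|+\|y\|=\alpha(\|y_0\|+\|y_1\|)\qquad(y=b,c,d).
\end{equation}
Put
$$P(z)=\{fs\mid f\text{ is a prefix of }z,\ s\in V\cup Va\}\subset\Gamma_0 .$$
The {\em spread} $\spr(U)$ of a finite set $U\subset\Gamma_0$ is the least cost of a word $z$ such that $z=1$ in $\Gamma_0$ and $U\subseteq P(z)P(z)^{-1}$.

\begin{lemma}\label{le:spread}
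Let $U\subset\Gamma_0$ be finite and $m=\spr(U)$.
\begin{itemize}
\item[1)] We have $m\le2\sum_{u\in U}|u|$. The set $U$ has $O(m^2+1)$ elements, each of length $O(m+1)$.
\item[2)] If all $u\in U$ are even and $U_i=\{u_i\mid u\in U\}$, then
$$\spr(U_0)+\spr(U_1)\le m/\alpha+9.$$
\item[3)] Let $t\in U$ be odd, $i\in\{0,1\}$, $T_0=1$ and $T_1=t_i$. Then
$$\spr\{T_j\,u_{i+j}\,T_{j+\eps(u)}^{-1}\mid u\in U,\ j=0,1\}\le m/\alpha+9.$$
\end{itemize}
\end{lemma}

\begin{proof}
For 1) use the unreduced word $\prod_{u\in U} uu^{-1}$, and note that $P(z)$ has at most $8(|z|+1)$ elements, of length at most $|z|+2$.

Let $z$ realize the spread of $U$. Replacing two adjacent letters from $\{b,c,d\}$ by their product does not change $P(z)$ and does not increase $\|z\|$. So we may assume that $z$ has no such adjacent letters; subwords $aa$ are not cancelled. Form the sections $z_0,z_1$ letter by letter, without reduction. They are trivial in $\Gamma_0$, and \eqref{eq:letters} gives
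$$\alpha(\|z_0\|+\|z_1\|)\le\|z\|+1.$$
The sections of elements of $V\cup Va$ lie in $V\cup\{a\}$. Hence $p\in P(z)$ implies $p_j\in P(z_j)$. For $u=pq^{-1}$ with $p,q\in P(z)$ we obtain
\begin{equation}\label{eq:pq}
u_j=p_j\,(q_{j+\eps(u)})^{-1}\in P(z_j)P(z_{j+\eps(u)})^{-1}.
\end{equation}
This proves 2).

To prove 3), apply \eqref{eq:pq} to $t$. We get $t_i=fs(hs')^{-1}$, where $z_i=ff'$, $z_{i+1}=hh'$ and $s,s'\in V\cup Va$. Consider the word
$$z'=f\cdot s{s'}^{-1}\cdot h'h\cdot s's^{-1}\cdot f'.$$
It is trivial in $\Gamma_0$ and costs at most $\|z_0\|+\|z_1\|+8$. Since $fs{s'}^{-1}=t_ih$ and $hh'=1$, its prefixes represent all prefixes of $z_i$ and all products of $t_i$ with prefixes of $z_{i+1}$. Thus $T_jP(z_{i+j})\subseteq P(z')$ for $j=0,1$, and 3) follows from \eqref{eq:pq}.
\end{proof}

\subsection{Single words}

The {\em descendants} of a reduced word $g$ are $g_0,g_1$ if $g$ is even, and $g_0g_1,g_1g_0$ if $g$ is odd. We single out five {\em types} of elements. The last column of the table is explained below.
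$$
\begin{array}{c|l|l}
\text{type }i&\text{condition}&\text{weight }\gamma^i\text{ (rounded)}\\ \hline
0&\bar g=ac&(1.0000,\ 1.1856,\ 0.8553)\\
1&\bar g=ad&(1.0663,\ 0.7013,\ 0.8315)\\
2&\bar g=b,\ g\in B&(0.9114,\ 0.7478,\ 0.4919)\\
3&\bar g=a&(0.8694,\ 1.1637,\ 1.0490)\\
4&\bar g=1,\ g\in B&(1.0808,\ 0.6098,\ 0.8161)
\end{array}
$$

\begin{lemma}\label{le:types}
Let $g'$ be a descendant of $g$. If $\bar g=ab$, then $g'$ has type $0$. If $g$ has type $i$, then $g'$ has type $i+1\pmod5$, except that for $i=2,4$ it may be even instead.
\end{lemma}

\begin{proof}
We have $\bar g_0\bar g_1=\varphi(\bar g)$, where $\varphi$ is the endomorphism $a\mapsto1$, $b\mapsto ac$, $c\mapsto ad$, $d\mapsto b$ of $\Gamma/\Gamma'$. It maps the odd classes $ab,ac,ad,a$ to $ac,ad,b,1$, respectively.

Let $g$ have type $1$ or $3$. We must show that $g_0g_1\in B$. Modulo $B$, the section $g_1$ is obtained from $g_0$ by the automorphism of $\gp{a,d}$ that swaps $a$ and $d$. Indeed, this holds for the generators $b,c,d,aba,aca,ada$ of $St(1)$, and $g$ has the same sections as $ga$. If $g_0\notin\gp{ad}B$, then $g_0g_1$ has the image $ad$ in the abelianization of $\Gamma/B$, which contradicts $\varphi(\bar g)\in\{1,b\}$. So $g_0\in\gp{ad}B$. The swap inverts $ad$, whence $g_0g_1\in B$.

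If $g\in B$, then $g$ is a product of conjugates of $b$, so $(\bar g_0,\bar g_1)$ lies in the group generated by $(a,c)$ and $(c,a)$. Comparing with $\varphi(\bar g)$, we see that it is $(a,c)$ or $(c,a)$ for type $2$, and $(1,1)$ or $(ac,ac)$ for type $4$.
\end{proof}

The first entry of $\NN\gamma$ is never smaller than the second. Hence applying $\NN,\NN,\SS,\NN,\SS$, in this order, is a linear map on weights. Its matrix is
$$\frac18\begin{pmatrix}22&14&10\\27&15&13\\24&8&8\end{pmatrix},$$
with Perron eigenvalue $\rho$. Let $\gamma^0$ be the Perron eigenvector with first entry $1$, and let $\theta=\rho^{1/5}=1.42587\ldots$. The other weights in the table are defined by
\begin{equation}\label{eq:cycle}
\NN\gamma^0=\theta\gamma^1,\quad \NN\gamma^1=\theta\gamma^2,\quad \SS\gamma^2=\theta\gamma^3,\quad \NN\gamma^3=\theta\gamma^4,\quad \SS\gamma^4=\theta\gamma^0.
\end{equation}

\begin{proposition}\label{pr:chain}
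There is a constant $C$ with the following property. Let $g(0),g(1),\ldots$ be reduced words, each a descendant of the previous one. Then
$$|g(j)|\le C(\theta^{-j}|g(0)|+1),$$
and at most $3j/5+C$ of the first $j$ terms are odd.
\end{proposition}

\begin{proof}
By Lemma \ref{le:types}, a run of odd terms has length at most $3$. Give the first even term the label $*$, and continue as follows. After a label $i$, the next term gets the label $i+1\pmod 5$ if it has this type. Otherwise it is even, $i\in\{2,4\}$, and it gets the label $*$. After a label $*$, the next term gets $*$ if it is even, and gets its type if this is $0$, $1$ or $3$. In the remaining case its class is $ab$; we then leave three terms unlabelled and give the following one, which has type $2$, the label $2$.

Put $\gamma^*=(0.869,\,1.163,\,0.855)$. Entrywise we have $\gamma^*\le\gamma^0$, $\gamma^*\le\gamma^3$, and
\begin{align*}
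\SS\gamma^*&=(1.724,\ 1.738,\ 2.032)\ \ge\ \theta\gamma^i\qquad(i=0,1,3,*),\\
\NN^3\SS\gamma^*&=(3.78775,\ 3.1045,\ 2.747)\ \ge\ (3.77,\ 3.10,\ 2.04)\ \ge\ \theta^4\gamma^2.
\end{align*}
Measure each labelled term with the weight of its label. By these inequalities, \eqref{eq:cycle} and Lemma \ref{le:weights}, from one labelled term to the next, $l\in\{1,4\}$ steps later, the norm is divided by at least $\theta^l$, up to an additive constant. This gives the first claim.

For the second, group each maximal run of odd terms with the even terms just before it. A group with at least two even terms has a proportion of odd terms at most $3/5$. Suppose that only one even term separates a run from the previous run. If this term has type $2$, the run has length $1$. Otherwise it has type $4$; then the run has length $2$ and the previous run is a single term of type $3$. These two groups together again have proportion at most $3/5$. The two ends of the sequence contribute a constant.
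\end{proof}

\section{Elements with prescribed sections}\label{se:sections}

In this section we show that \eqref{eq:contract} can be reversed up to a constant factor.

Let $\Psi=\zeta\circ\zeta\circ\sigma\circ\zeta\circ\sigma$, and let $(\Phi,l,\Lambda)$ be either $(\zeta,1,\lambda)$ or $(\Psi,5,8\rho)$. By item 3) of Lemma \ref{le:weights}, $\Phi$ multiplies the norm of a syllable word by $\Lambda$, for the weight $\gamma^\circ$ or $\gamma^0$ respectively. So for fixed $h\in K$ a word for $\Phi^t(h)$ has length $O(\Lambda^t)$ and is computed in this time.

For a set $W$ of vertices of one level put $\sigma W=1W$ and $\zeta W=0(Wa)\cup1W$. Let $W_t$ be the image of the one-point set $\{\text{root}\}$ under $\Phi^t$. For $\Phi=\zeta$ this is the whole level $t$, and for $\Phi=\Psi$ it consists of $8^t$ vertices of level $5t$. In both cases $|W_1|<\Lambda$. By Lemma \ref{le:subst},
$$\Phi^t(h)=\prod_{w\in W_t}\iota_w(h),$$
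where $\iota_w(h)$ is supported at $w$ and has section $h$ or $h^a$ there, the choice depending only on $w$. The identity $\Phi^{t+r}=\Phi^t\circ\Phi^r$ identifies $W_{t+r}$ with $W_t\times W_r$ in such a way that $\iota_{(w,w')}=\iota_w\circ\iota_{w'}$.

\begin{proposition}\label{pr:write}
Let $x\in St(lt)$ have trivial sections on level $lt$ outside $W_t$, and let its sections on $W_t$ be elements of $M$ given by words of length at most $m$, where $m\ge1$. Then a word for $x$ of length $O(m\Lambda^t)$ can be computed in time $O(m\Lambda^t)$.
\end{proposition}

\begin{proof}
For $f:W_t\to K$ put $P_t(f)=\prod_w\iota_w(f(w))$. The map $P_t$ is a homomorphism $K^{W_t}\to K$, and it sends the constant function $h$ to $\Phi^t(h)$. The element $x$ is a product of $O(m)$ elements $P_t(f)$ with $f:W_t\to\CC\cup\{1\}$. So it suffices to treat such functions $f$.

Fix $r$ so large that $4|\CC||W_1|^r<\Lambda^r$ and $M$ acts nontrivially on level $lr$. Since $M$ is normal, it then fixes no vertex of this level. So every $w'\in W_r$ is moved by some $s(w')\in\CC$.

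We use the double commutator identity familiar from the study of normal subgroups of branch groups \cite{G00}: if $s$ moves a vertex and $g,g'$ are supported at this vertex, then
\begin{equation}\label{eq:double}
[[s,g],g']=[g,g'].
\end{equation}
Indeed, $[s,g]=(g^{-1})^sg$, and $(g^{-1})^s$ commutes with $g$ and $g'$.

Let $f:W_t\times W_r\to\CC\cup\{1\}$. For $w'\in W_r$ and $y=[h,h']\in\CC$, define $f_{w',y}:W_t\to\CC\cup\{1\}$ to be $s(w')$ at those $w$ where $f(w,w')=y$, and $1$ elsewhere. Then
\begin{equation}\label{eq:rec}
P_{t+r}(f)=\prod_{w'\in W_r}\ \prod_{y=[h,h']\in\CC}
\Big[\big[P_t(f_{w',y}),\ \Phi^t(\iota_{w'}(h))\big],\ \Phi^t(\iota_{w'}(h'))\Big].
\end{equation}
To see this, note that the factor indexed by $(w',y)$ is the image under $P_t$ of the function $w\mapsto[[f_{w',y}(w),\iota_{w'}(h)],\iota_{w'}(h')]$. By \eqref{eq:double}, this function equals $\iota_{w'}(y)$ where $f(w,w')=y$, and it is trivial elsewhere.

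We use \eqref{eq:rec} as a recursive definition of a word for $P_t(f)$, starting from fixed words for $t<r$. Each factor contains $P_t(f_{w',y})^{\pm1}$ four times, and its other ingredients are $\Phi^t$-images of elements of a fixed finite set. So the maximal length $c_t$ of these words satisfies
$$c_{t+r}\le4|\CC||W_1|^r\,c_t+O(\Lambda^t).$$
By the choice of $r$ we get $c_t=O(\Lambda^t)$. The running time obeys the same recurrence.
\end{proof}

\begin{corollary}\label{co:growth}
The ball of radius $n$ in $\Gamma$ has $\exp\Theta(n^{\log2/\log\lambda})$ elements.
\end{corollary}

\begin{proof}
The upper bound $\exp O(n^{\log2/\log\lambda})$ is the main theorem of \cite{B98}. By Proposition \ref{pr:write} with $\Phi=\zeta$, a ball of radius $O(\lambda^t)$ contains at least $2^{2^t}$ elements.
\end{proof}

\begin{theorem}\label{th:sections}
Let $x\in\Gamma$ be given by the parities $\eps(x_w)$ for $|w|<L$ and by words of length at most $m$ for the sections $x_w$ with $|w|=L$, where $m\geq1$. Then a word for $x$ of length $O(m\lambda^L)$ can be computed in time $O(m\lambda^L)$.
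\end{theorem}

\begin{proof}
The subgroup $M\times M\le M$ is normal and of finite index in $\Gamma$. Fix a transversal for it. Put $y(w)=x$ at the root, and define recursively
$$y(w)=\big(y(w0),y(w1)\big)\,r(w),$$
where $y(w0),y(w1)\in M$ and $r(w)$ is in the transversal. Below the root, $y(w)$ and hence $r(w)$ lie in $M$. We have
$$x=y^{[L]}\,r^{[L-1]}\cdots r^{[1]}\,r^{[0]},$$
where $y^{[j]},r^{[j]}\in St(j)$ have the sections $y(w)$ and $r(w)$ on level $j$.

Further, $y(w)=x_wq(w)$, where $q=1$ at the root and $q(wi)$ is the section of $q(w)r(w)^{-1}$ at $i+\eps(x_w)$. By \eqref{eq:half} the lengths $|q(w)|$ are bounded by an absolute constant. Proposition \ref{pr:write} now gives words of length $O(m\lambda^L)$ for $y^{[L]}$ and $O(\lambda^j)$ for $r^{[j]}$.

The coset of $x_w$ modulo $M\times M$ is determined by $\eps(x_w)$ and the cosets of $x_{w0}$ and $x_{w1}$. So all these cosets are computed from level $L$ upwards in time $O(m2^L)$. The elements $r(w)$ and $q(w)$ are then found from the root downwards, in constant time each.
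\end{proof}

\section{The Simultaneous Conjugacy Problem}

In this section we give the algorithm for tuples and prove that its search bound is optimal up to a power of $\log n$.

\subsection{The algorithm}

A {\em system} $\Sigma$ is a finite set of pairs $(u,v)$ of reduced words. A {\em solution} is an element $x\in\Gamma$ such that $u^x=v$ in $\Gamma$ for all pairs. As in \cite{GW,LMU}, we keep track of the set
$$Q(\Sigma)=\{Kx\mid x\text{ is a solution of }\Sigma\}.$$
Suppose that $\eps(u)=\eps(v)$ for all pairs. For each $e\in\{0,1\}$ we define the {\em children} of $\Sigma$.
\begin{itemize}
\item[(S)] If all words are even, put $\Sigma_{e,j}=\{(u_j,v_{j+e})\mid(u,v)\in\Sigma\}$ for $j=0,1$.
\item[(N)] Otherwise fix a pair $(t,t')\in\Sigma$ of odd words. Put $T_0=T_0'=1$, $T_1=t_0$, $T_1'=t'_e$, and
$$\Sigma_{e,0}=\big\{\big(T_ju_jT_{j+\eps(u)}^{-1},\ T'_jv_{j+e}(T'_{j+\eps(u)})^{-1}\big)\ \big|\ (u,v)\in\Sigma,\ j=0,1\big\}.$$
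\end{itemize}

\begin{lemma}\label{le:branch}
An element $x=(x_0,x_1)a^e$ of $\Gamma$ solves $\Sigma$ if and only if:
\begin{itemize}
\item in case {\rm(S)}, $x_j$ solves $\Sigma_{e,j}$ for $j=0,1$;
\item in case {\rm(N)}, $x_0$ solves $\Sigma_{e,0}$ and $x_1=t_0^{-1}x_0t'_e$.
\end{itemize}
Hence $Q(\Sigma)$ is computed in constant time from the $Q$-sets of the children and, in case {\rm(N)}, the cosets $Kt_0$, $Kt'_0$, $Kt'_1$.
\end{lemma}

\begin{proof}
The equation $ux=xv$ is equivalent to $u_jx_{j+\eps(u)}=x_jv_{j+e}$ for $j=0,1$. This settles case (S). In case (N), the equation for $(t,t')$ with $j=0$ says that $x_1=T_1^{-1}x_0T'_1$. Substituting $x_j=T_j^{-1}x_0T_j'$ in all equations gives $\Sigma_{e,0}$. The last claim follows from Lemma \ref{le:K}.
\end{proof}

To {\em clean} a system we do the following. The pair of empty words is deleted. If $\eps(u)\ne\eps(v)$ for some pair, the system is {\em rejected}. If two pairs have the same first word, we compare their second words in $\Gamma$; we delete one of the pairs if these are equal, and reject the system otherwise. A rejected system has $Q=\emptyset$.

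Let $s(\Sigma)$ be the spread of the set of first words plus the spread of the set of second words, and put $\delta(\Sigma)=\max\{s(\Sigma)-100,0\}$. This quantity is used only in the analysis, and cleaning does not increase it. Lemma \ref{le:spread} gives $\sum_js(\Sigma_{e,j})\le s(\Sigma)/\alpha+18$ for each $e$. Since $100/\alpha+18<100$, it follows that
\begin{equation}\label{eq:delta}
\sum_j\delta(\Sigma_{e,j})\le\delta(\Sigma)/\alpha\qquad(e=0,1).
\end{equation}

Fix a constant $R$ so large that every system with a word longer than $R$ has $\delta\ge1$, and so that $R\ge2C$ for the constant $C$ of Proposition \ref{pr:chain}. There are finitely many {\em small} systems, those whose words have length at most $R$. The algorithm contains a fixed table that lists, for each of them, the set $Q$ and one solution in each coset of $Q$.

\smallskip
{\bf Stage 1.} [Construction of the tree.] Place the input system at the root. Clean every new node. If it is rejected or small, it is a leaf. Otherwise it is an {\em inner} node, and we attach its children.

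{\bf Stage 2.} [Computing the sets $Q$.] Going from the leaves to the root, compute $Q$ by the table and Lemma \ref{le:branch}. The input has a solution if and only if $Q\ne\emptyset$ at the root.

{\bf Stage 3.} [Writing a conjugator.] Select the root and a coset in its $Q$-set. At each selected inner node, select a value of $e$, the children $\Sigma_{e,j}$, and cosets in their $Q$-sets that produce the coset already chosen. Take solutions from the table at the selected leaves. By Lemma \ref{le:branch} this determines a solution $y(\Sigma)$ at each selected node. Write the solution $x$ at the root as a word by Proposition \ref{pr:search} below.
\smallskip

\begin{proposition}\label{pr:decide}
On an input of total length $n$, the words at inner nodes of level $j$ have length $O(n\alpha^{-j})$, and Stages 1 and 2 take time $O(n^\kappa)$.
\end{proposition}

\begin{proof}
The root has $\delta\le2n$ and is cleaned in time $O(n^2\log n)$. By \eqref{eq:delta}, an inner node of level $j$ has $1\le\delta\le2n\alpha^{-j}$, so $j\le\log_\alpha2n$. Moreover, the sum of $\delta$ over level $j$ is at most $2n(2/\alpha)^j$.

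The first words of a cleaned system are distinct. So by Lemma \ref{le:spread} an inner node has $O(\delta^2)$ pairs, and its words have length $O(\delta)$. Forming its children, sorting their pairs and solving the word problems needed for cleaning takes time $O(\delta^3\log2\delta)=O(\delta^{3.1})$. As $\alpha^{3.1}<2$, the total time is, up to a constant factor, at most
$$\sum_{j\le\log_\alpha2n}n\Big(\frac2\alpha\Big)^j(n\alpha^{-j})^{2.1}
=n^{3.1}\sum_{j\le\log_\alpha2n}\Big(\frac2{\alpha^{3.1}}\Big)^j=O(n^\kappa).\qedhere$$
\end{proof}

\begin{proposition}\label{pr:search}
Let $1<\beta<2$ be fixed, and suppose that the words at inner nodes of level $j$ have length $O(n\beta^{-j})$. Then Stage 3 can be carried out in time $O(n^{\log\lambda/\log\beta})$.
\end{proposition}

\begin{proof}
There is $L=\log_\beta n+O(1)$ such that all inner nodes have level less than $L$. For each vertex $w$ of level $j\le L$ we compute a representation $x_w=p\,y\,q$. Here $p,q$ are reduced words, and $y$ is either $1$ or the symbol $y(\Sigma)$ for a selected inner node $\Sigma$ of level $j$. The parity of $y(\Sigma)$ is known from its coset, so the representation determines $\eps(x_w)$.

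A section of $pyq$ is a product of sections of $p$, $y$ and $q$. A section of $y(\Sigma)$ is $y(\Sigma')$ or $t_0^{-1}y(\Sigma')t'_e$ for a selected child $\Sigma'$. We absorb $t_0^{-1}$ and $t'_e$ into $p$ and $q$, and we absorb $y(\Sigma')$ as well if $\Sigma'$ is a leaf. By \eqref{eq:half}, the maximal length $m_j$ of $p$ and $q$ on level $j$ satisfies
$$m_{j+1}\le m_j/2+O(n\beta^{-j}+1).$$
Hence $m_j=O(n\beta^{-j}+1)$, and the computation takes time $O(\sum_{j\le L}2^j(m_j+1))=O(2^L)$. On level $L$ we obtain words of bounded length for all $x_w$. Theorem \ref{th:sections} produces a word for $x$ in time $O(\lambda^L)$.
\end{proof}

Since $\log\lambda/\log\alpha=\kappa+1$, the last two propositions prove the main theorem.

\begin{theorem}\label{th:main}
For tuples of total length $n$, the Simultaneous Conjugacy Problem in $\Gamma$ is decidable in time $O(n^\kappa)$. If the tuples are conjugate, a conjugating word is computed in time $O(n^{\kappa+1})$.
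\end{theorem}

\subsection{The lower bound}

Call a pair $(x,y)$ of elements of $M$ {\em good} if $x$ commutes with $a$ and $y$ commutes with $V$. Its {\em defect} is $y^{-1}x$. We construct good pairs in which $x$ is much longer than the defect.

\begin{lemma}\label{le:path}
Let $(x,y)$ be good, $L\ge1$, and $y^{-1}x=h(1)\cdots h(2^{L-1})$ with $h(i)\in M$. Put $p(i)=yh(1)\cdots h(i)$. There is a good pair $(X,Y)$ of elements of $St(L)$ such that, on level $L$:
\begin{itemize}
\item[1)] every section of $X$ is one of the $p(i)$ with $i\ge1$;
\item[2)] $Y^{-1}X$ has the sections $h(1),\ldots,h(2^{L-1})$ at distinct vertices, the first of which is $1^L$, and trivial sections elsewhere.
\end{itemize}
\end{lemma}

\begin{proof}
We use the well-known form of the Schreier graph of level $L$ (see \cite{BG}). The generator $a$ matches the vertices in pairs and has trivial sections. The group $V$ fixes $1^L$ and $1^{L-1}0$, with sections in $V$ and in $\gp a$, respectively. It matches the other vertices in pairs and has trivial sections at them. By transitivity, the two matchings form a path
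$$w(0)=1^L,\ w(1),\ \ldots,\ w(2^L-1)=1^{L-1}0,$$
in which $a$ joins $w(2i-2)$ to $w(2i-1)$, and $V$ joins $w(2i-1)$ to $w(2i)$.

Let $X$ have the section $p(i)$ at both $w(2i-2)$ and $w(2i-1)$. Let $Y$ have the section $p(i-1)$ at $w(2i-2)$ and the section $p(i)$ at $w(2i-1)$. Both elements lie in $M$, and $X$ commutes with $a$. The sections of $Y$ agree on the pairs joined by $V$, and at the two ends of the path they are $y$ and $x$. So $Y$ commutes with $V$. Properties 1) and 2) hold by construction.
\end{proof}

\begin{theorem}\label{th:optimal}
There is a constant $C$ such that for all large $n$ there are $u,v\in\Gamma$ with $|u|+|v|\le n$ for which the equations $b^x=u$, $(ac)^x=v$ have exactly one solution $x\in\Gamma$, and
$$|x|\ge n^{\kappa+1}/(\log n)^C.$$
\end{theorem}

\begin{proof}
Say that a pair of numbers $(m,\ell)$ is {\em attained} if there is a good pair $(x,y)$ with $|x|\ge\ell$ whose defect is a product of at most $m$ elements of $\CC$. We claim that for some constant $D\ge2$:
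\begin{quote}
if $(m,\ell)$ is attained, $\ell\ge Dm$ and $2\le2^L\le m$, then $(D\alpha^Lm,\ \lambda^L\ell/D)$ is attained.
\end{quote}
Indeed, cut the defect into $2^{L-1}$ products of $O(m/2^L)$ generators and apply Lemma \ref{le:path}. By Proposition \ref{pr:write} the new defect has length $O(\lambda^Lm/2^L)=O(\alpha^Lm)$. Every section of $X$ on level $L$ has length at least $\ell-O(m)$. So \eqref{eq:contract} gives $|X|\ge\lambda^L\ell/D$ if $D$ is large enough.

To start, take $y=1$ and $x=(h,h)$, where $h\in M$ is fixed and sufficiently long. Apply Lemma \ref{le:path} with $h(1)=x$ and all other $h(i)$ trivial. The new defect is $\sigma^L(x)$, of length $O(2^L)$. All sections of $X$ on level $L$ equal $x$, so by \eqref{eq:contract} the length of $X$ is at least a constant multiple of $\lambda^L$. Taking $L$ large, we attain a pair $(m,\ell)$ with $m\ge2D^2$ and $\ell\ge Dm$.

Now apply the claim repeatedly with $L=\lfloor\log_2m\rfloor$. Since $2^L\ge D^2$, the inequality $\ell\ge Dm$ is preserved, and each step replaces $m$ by at least $m^{1+1/\kappa}$. Using a smaller $L$ in the last step, we bring $m$ within a constant factor of $n$ in $O(\log\log n)$ steps. As $\lambda=\alpha^{\kappa+1}$, each step multiplies $\ell/m^{\kappa+1}$ by the constant $D^{-\kappa-2}$. We obtain a good pair $(x,y)$ whose defect $g$ has length at most $n/5$, and with $|x|\ge n^{\kappa+1}/(\log n)^C$.

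Put $u=b^g$ and $v=a\cdot c^g$. Since $x=yg$ commutes with $a$, and $y$ commutes with $V$, we have $b^x=u$ and $(ac)^x=v$. The subgroup $\gp{b,ac}$ is normalized by $c$ and generates $\Gamma$ together with $c$, so its index is at most $2$. By Lemma \ref{le:K} its centralizer is trivial, and the solution is unique.
\end{proof}

\section{The Conjugacy Problem for single elements}

In this section $k=1$. Let $\CL(n)$ be the maximal length of a shortest conjugator for conjugate elements $u,v$ with $|u|+|v|\le n$. Let $\pi(n)$ be the maximal order of an element of length at most $n$.

\begin{theorem}\label{th:single}
The Conjugacy Search Problem in $\Gamma$ is solvable in time $O(n^{\log\lambda/\log\theta})$, where $\log\lambda/\log\theta<2.546$. In particular, $\CL(n)=O(n^{2.546})$.
\end{theorem}

\begin{proof}
For a system with one pair $(t,t')$, rule (N) produces the pair of empty words and the pair $(t_0t_1,\,t'_et'_{e+1})$. So every node has at most one pair, and along a branch each word is a descendant of the previous one. By Proposition \ref{pr:chain} and the choice of $R$, the words at inner nodes of level $j$ have length $O(n\theta^{-j})$. In particular, the tree has height at most $\log_\theta n+O(1)$.

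An inner node is now processed in time $O(\delta)$. By \eqref{eq:delta}, Stages 1 and 2 take time $O(n(2/\alpha)^{\log_\theta n})=O(n^{2.37})$. For Stage 3 apply Proposition \ref{pr:search} with $\beta=\theta$.
\end{proof}

For the lower bound we use the sets $W_t$ of Section \ref{se:sections} with $\Phi=\Psi$, so that $\Lambda=8\rho>47$. In the subtree spanned by $W_t$, the vertices of consecutive levels have $2,2,1,2,1$ children, repeated periodically. So Lemma \ref{le:weights} and \eqref{eq:cycle} give
\begin{equation}\label{eq:sparse}
\sum_{w\in W_t}|x_w|\le C\rho^{-t}|x|+C_t\qquad(x\in\Gamma).
\end{equation}
Here and below, constants denoted by $C$ do not depend on $t$, and those denoted by $C_t$ may do so.

Let $W$ be a set of vertices of one level that contains $o=1\cdots1$. If $W$ is an orbit of $\gp f$, we call it a {\em cycle} of $f$ with {\em return} $(f^{|W|})_o$.

\begin{lemma}\label{le:cycle}
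For every $y\in\Gamma$ of type $0$ and every $t\ge0$, some $f\in\Gamma$ of type $0$ has the cycle $W_t$ with return $y$.
\end{lemma}

\begin{proof}
Let $g$ have a cycle $W$. An even element $f$ with $f_1=g$ has the cycle $\sigma W$. An odd element $f$ with $f_1f_0=g$ and $Wf_1=Wa$ has the cycle $\zeta W$. In both cases the return is unchanged. The type of an odd $f$ is read off from $\varphi(\bar f)=\bar g$. We use four constructions.
\begin{itemize}
\item[(a)] Let $g$ have type $0$, so that $g\in Kac\cup Kca$. Multiplying $abab=(ca,ac)$ or $baba=(ac,ca)$ by an element of $1\times K$, we get $f$ of type $4$ with $f_1=g$.
\item[(b)] Let $g$ have type $3$, so that $g\in Ka\cup Kcac$. In the same way, $aba=(c,a)$ or $babab=(aca,cac)$ gives $f$ of type $2$ with $f_1=g$.
\item[(c)] Let $g$ have type $4$ or $2$, and let all vertices of $W$ begin with $1$. Put $f=acac\cdot(g,1)\cdot a=(dag,ad)a\in\Gamma$. Then $f_1f_0=g$, and $Wf_1=Wa$ because $d$ fixes the vertices that begin with $0$. The type of $f$ is $3$ or $1$, respectively.
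\item[(d)] Let $g$ have type $1$. If $g\in adB$, put $f=(ag,a)a$. Otherwise $g\in daB$, and we put $f=(a,ga)a$. Since $aca=(d,a)$, $c=(a,d)$ and $B\times B\le\Gamma$, we have $f\in\Gamma$. Also $f_1f_0=g$, $Wf_1=Wa$, and $f$ has type $0$.
\end{itemize}
Applying (a), (c), (b), (c), (d) in this order leads from type $0$ back to type $0$, and from $W$ to $\Psi W$. The lemma follows by induction on $t$.
\end{proof}

\begin{theorem}\label{th:single-lower}
We have $\CL(n)\ge n^{1+\nu-o(1)}$ and $n^{\nu-o(1)}\le\pi(n)=O(n^\nu)$.
\end{theorem}

\begin{proof}
The order of an even element is the larger of the orders of its descendants. The order of an odd element is twice the order of either descendant. By Proposition \ref{pr:chain}, after $j=\lceil\log_\theta n\rceil$ steps the descendants have bounded length, so $\pi(n)=O(2^{3j/5})=O(n^\nu)$.

For the lower bounds fix a large $t$ and put $r=8^t$. In each of the finitely many cosets of $M$ of type $0$ choose a representative $y^\circ$, and for it an element $f$ as in Lemma \ref{le:cycle} with return $y^\circ$. Call $(y,y')$ {\em admissible} if $y$ has type $0$, $y'=y^x$ for some $x\in M$, and $\ord(y)$ exceeds the orders of all the chosen $f$. Let $m$ be an upper bound for $|y|+|y'|$, and let $\ell$ be a lower bound for the lengths of all conjugators of $y$ to $y'$ in $\Gamma$.

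From such a pair we construct another one. Let $y,y'\in My^\circ$, and let $f$ correspond to $y^\circ$. Put $w(i)=of^i$ and $F(i)=(f^i)_o$, so that $F(r)=y^\circ$. Choose a factorization
$$y=h(0)\cdots h(r-1)\,y^\circ,\qquad h(i)\in M.$$
Let $G\in St(5t)$ have the section $h(i)^{F(i)}$ at $w(i)$ for $0\le i<r$, and trivial sections elsewhere on level $5t$. Put $u=Gf$. Then
$$U(i):=(u^i)_o=h(0)\cdots h(i-1)F(i)\qquad(0\le i\le r).$$
So $u$ has type $0$ and has the cycle $W_t$ with return $y$, whence $\ord(u)\ge8^t\ord(y)$. Define $u'$ and $U'(i)$ from $y'$ in the same way. The element of $St(5t)$ with sections $U(i)^{-1}xU'(i)$ at $w(i)$, and trivial sections elsewhere, lies in $M$ and conjugates $u$ to $u'$. Thus $(u,u')$ is admissible.

Let $Z\in\Gamma$ be any conjugator of $u$ to $u'$. It maps $W_t$ to an orbit of $u'$ on which the sections of $(u')^r$ are conjugate to $y$. Outside $W_t$ the elements $u'$ and $f$ have the same action and the same sections. Since $\ord(y)>\ord(f)$, we conclude that $W_tZ=W_t$. If $w(i)Z=w(j)$, then $U(i)Z_{w(i)}U'(j)^{-1}$ conjugates $y$ to $y'$. Let $H$ bound the lengths of $U(i)$ and $U'(i)$ for $i<r$. Then $|Z_w|\ge\ell-2H$ for all $w\in W_t$, and \eqref{eq:sparse} gives
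$$|Z|\ge C^{-1}\Lambda^t(\ell-2H)-C_t.$$

We use two kinds of factorization. In the estimates for the new values $m',\ell'$ we assume that $m$ and $\ell$ are large in terms of $t$, so that the terms $C_t$ can be absorbed.
\begin{itemize}
\item[(i)] All $h(i)$ except the last are trivial. Then $H\le C_t$. The element $G$ is supported at one vertex, so it is conjugate, by an element of length at most $C_t$, to $\sigma^{5t}(g)$ for some $g\in M$ with $|g|\le m+C_t$. We may take
$$m'=C\,32^tm,\qquad \ell'=C^{-1}\Lambda^t\ell.$$
\item[(ii)] A product of $O(m)$ elements of $\CC$ is cut into $r$ nearly equal parts $h(i)$. Then $H\le Cm$, and $|G|\le C\Lambda^tm/8^t$ by Proposition \ref{pr:write}. If $\ell\ge Cm$ with $C$ large enough, we may take
$$m'=C\rho^tm,\qquad \ell'=C^{-1}\Lambda^t\ell.$$
\end{itemize}

Admissible pairs with arbitrarily large $\ell$ exist. Indeed, Lemma \ref{le:cycle} provides elements of type $0$ of arbitrarily large order, and by Lemma \ref{le:K} each of them has infinitely many $M$-conjugates. Start with such a pair. As $\Lambda>32$ and $t$ is large, repeated use of (i) leads to $\ell\ge Cm$. From then on use (ii), which preserves this inequality. Each step multiplies $m$ by $C\rho^t$, multiplies $\ell$ by $C^{-1}(8\rho)^t$, and multiplies the order by at least $8^t$. Since the values of $m$ form a geometric progression,
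$$\liminf_{n\to\infty}\frac{\log\CL(n)}{\log n}\ge\frac{t\log8\rho-\log C}{t\log\rho+\log C},\qquad
\liminf_{n\to\infty}\frac{\log\pi(n)}{\log n}\ge\frac{t\log8}{t\log\rho+\log C}.$$
Letting $t\to\infty$ completes the proof.
\end{proof}

\end{document}
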